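\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Cover time fluctuations]{Fluctuations of the cover time\\ of a random walk on a transitive graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
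\subjclass[2020]{60J27; 60G70; 05C81}
\keywords{Cover time. Transitive graph. Tightness. Superconcentration.}

\begin{abstract}
Let $\CC$ be the cover time of a finite vertex-transitive graph, of any degree and with any invariant edge weights, and let $\lambda_1\le\lambda_2\le\cdots$ be the positive eigenvalues of its Laplacian. We prove that the variance of $\sqrt{\CC}$ is within absolute constants of $\max_k(\lambda_1^{-1}+\dots+\lambda_k^{-1})/\log(k+1)$, with exponential tails on the corresponding scale. This gives a necessary and sufficient condition for tightness of the centered cover time, for all sequences of transitive graphs.
\end{abstract}
\maketitle

\section{Introduction}
This section states the results, compares them with earlier work, and outlines the proof.

\subsection{Notation and main result}
Let $X$ be an irreducible continuous time Markov chain with symmetric jump rates on a finite set $V$, $|V|\ge2$. We assume that $X$ is \emph{transitive}: the group $\Gamma$ of permutations preserving the rates acts transitively on $V$. The cover time $\CC$ is the first time by which every vertex has been visited. Its law does not depend on the starting point. Write $\tcov=\bE\CC$, and let $\thit$ be the largest mean hitting time. Let $0=\lambda_0<\lambda_1\le\dots\le\lambda_{|V|-1}$ be the eigenvalues of minus the generator, and set
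\begin{equation}\label{tstar}
t_*:=\max_{1\le k<|V|}\ \frac1{\log(k+1)}\sum_{j=1}^k\frac1{\lambda_j}\,.
\end{equation}
Throughout, $c$ and $C$ are positive \emph{absolute} constants whose values may change, and $\asymp$ means comparability up to such constants.

\begin{theorem}\label{main}
For every transitive chain,
\begin{equation}\label{var}
\Var(\CC)\asymp t_*\,\tcov\,,\qquad \Var\big(\sqrt{\CC}\big)\asymp t_*\,.
\end{equation}
Moreover, $\thit\le C\sqrt{t_*\tcov}$, and for all $x\ge0$,
\begin{equation}\label{tail}
\bP\big(|\CC-\tcov|\ge x\sqrt{t_*\tcov}\big)\le Ce^{-cx}.
\end{equation}
\end{theorem}

The fluctuations are thus always at least of order $\thit$, the scale of the limit laws recalled below. The theorem decides when they are of exactly this order.

\begin{corollary}\label{tight}
Along a sequence of transitive chains, $(\CC-\tcov)/\thit$ is tight if and only if $t_*\tcov=O(\thit^2)$. If this condition fails, no other centering gives tightness.
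\end{corollary}

Recall that $\thit\asymp\sum_{j\ge1}\lambda_j^{-1}$ for transitive chains, and that $\tcov\le C\thit\log|V|$ by \cite{Ma}. Tightness therefore follows from the purely spectral condition $t_*=O(\thit/\log|V|)$. This condition holds for the tori $\bZ_n^2\times\bZ_h$, uniformly in $1\le h\le n$, where $t_*\asymp n^2(1+h/\log n)$. It also holds for every translation invariant walk on $\bZ_n$ with rates comparable to $|x-y|^{-2}$, where $t_*\asymp n$. On $\bZ_n\times\bZ_h$ with $h\le n$ one has $t_*\asymp n^2$, so $\sqrt\CC$ fluctuates on the scale $n$ whatever the aspect ratio.

If the total jump rate is one, then the number of steps needed to cover has variance $\Var(\CC)-\tcov$, while $t_*\ge c|V|/\log|V|$. So the first relation in \eqref{var} also holds in discrete time, once $|V|\ge C$.

Most of the work concerns a Poissonian version of the problem. Let $\nu$ be the law of the chain started from a uniform vertex and run for an independent exponential time of mean $t_*$. We write $w$ both for such a path and for its range. Let independent paths of law $\nu$ arrive at the times of a Poisson process of rate $1/t_*$. For $A\subset V$, let $T(A)$ be the first time at which the paths that have arrived cover $A$, and put $T=T(V)$.

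\begin{theorem}\label{soup}
Let $m$ be the median of $T$. For all $x\ge0$,
\[
\bP\big(|T-m|\ge x\sqrt{t_*m}\big)\le Ce^{-cx}.
\]
\end{theorem}

\subsection{Background and related results}
Aldous \cite{Al} proved that $\CC/\tcov\to1$ when $\thit=o(\tcov)$, and Hermon \cite{He} gave a spectral form of this criterion for transitive chains. Ding, Lee and Peres \cite{DLP} related $\tcov$ to the maximum of the Gaussian free field. By this route Ding \cite{Di}, for trees, and Zhai \cite{Zh}, for all graphs, obtained exponential concentration on the scale $\sqrt{\thit\tcov}$. For transitive chains, Theorem \ref{main} replaces $\thit$ in that bound by the correct quantity $t_*$, which can be smaller by a factor $\log|V|$. It is an instance of superconcentration \cite{Ch}.

Fluctuations of order $\thit$ have been established for particular geometries. Belius \cite{Be} found a Gumbel limit on tori of dimension at least three. Berestycki, Hermon and Teyssier \cite{BHT} extended it to transitive graphs of bounded degree whose squared diameter is $o(|V|/\log|V|)$. In these cases the last unvisited vertices are asymptotically independent.

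The logarithmically correlated cases are harder. On the binary tree, tightness is due to Bramson and Zeitouni \cite{BZ}, and the limit law to Cortines, Louidor and Saglietti \cite{CLS} and to Dembo, Rosen and Zeitouni \cite{DRZ}. The last paper is the starting point of the present one. Tightness on the sphere was proved in \cite{BRZ}. Limit laws have recently been obtained for wired planar domains \cite{LS}, for Brownian motion on the two-dimensional torus \cite{DRZ2}, and for $\bZ_n^2$ \cite{Zo}, the last answering a question in \cite{DPRZ}.

These limit laws are more precise than Theorem \ref{main} for the spaces they treat, as we identify neither the centering nor a limit. Their proofs need sharp information on the Green function and sharp barrier estimates, which are not available on a general transitive graph. Our proof uses neither, and it uses no isomorphism theorem.

Several ingredients have precedents. As in \cite{BZ}, we rule out a flat stretch of the distribution function by following it through the scales. As in \cite{CLS,DRZ}, we first change the clock so as to gain independence. The Poisson model is a form of finitary random interlacements \cite{Bo}, and chains with uniform restarts are used in \cite{HS}. Lemmas \ref{sub} and \ref{anti} are analogues of the Sudakov--Fernique inequality and of the Gaussian anti-concentration bound of \cite{CCK}.

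\subsection{Structure of the paper}
Section \ref{s-real} deduces \eqref{tail} from Theorem \ref{soup}, and Section \ref{s-lower} completes the proofs of Theorem \ref{main} and Corollary \ref{tight}.

Theorem \ref{soup} is proved in Section \ref{s-main}, as follows. If $T$ is not concentrated, there is a time $t$ such that a mild exponential weight of $T-t$ has mean much larger than $\bP(T>t)$. We pass this excess to smaller and smaller sets. The restriction to a smaller set is made on the event that a sparse random set is covered by time $t$, which limits overcounting. A mild weight on one set hardly delays the covering of the rest, so this event costs little. The cost is repaid by slowing down the paths that hit the current set. At the last scale the excess is impossible. The lemmas behind these steps are proved in Sections \ref{s-cor} and \ref{s-cell}.

\section{From the Poisson model to real time: proof of \eqref{tail}}\label{s-real}

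\subsection{Preliminaries}
From now on we scale time so that $t_*=1$, and we write $\sigma=\sqrt m$. Fix $o\in V$, let $\pi$ be the uniform measure, and put $p_u(x,y)=\bP_x(X_u=y)/\pi(y)$. Kernels are composed with respect to $\pi$. By transitivity, $N(u):=p_u(o,o)=\sum_je^{-\lambda_ju}$ and $|p_u-1|\le N(u)-1$. By \eqref{tstar},
\begin{equation}\label{weyl}
\lambda_k\ge \frac{k}{\log(k+1)}\ge\max\{1,ck^{2/3}\}\qquad(k\ge1).
\end{equation}
Consequently
\begin{equation}\label{heat}
N(u)\le Cu^{-3/2}\quad(u\le2),\qquad N(u)-1\le Ce^{-u}\quad(u\ge1).
\end{equation}
Let $G_\kappa=\int_0^\infty e^{-\kappa u}p_u\,du$, $G=G_1$ and $R=G(o,o)=\sum_j(\lambda_j+1)^{-1}$. For $\kappa\ge1$ the kernel $G-G_\kappa$ is positive semidefinite with constant diagonal, so
\begin{equation}\label{vk}
0\le G-G_\kappa\le v(\kappa):=\sum_{j\ge0}\frac{\kappa-1}{(\lambda_j+1)(\lambda_j+\kappa)}\le C\log(2\kappa).
\end{equation}
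For the last bound use \eqref{tstar} for $j\le\kappa^3$ and \eqref{weyl} for $j>\kappa^3$.

Let $H_B$ be the hitting time of $B$, and put $\capa(B)=\nu(w\cap B\ne\emptyset)=\bE_\pi e^{-H_B}$. Since $G(\cdot,o)$ has mean one, the strong Markov property gives $1\ge\bE_\pi[e^{-H_B}G(X_{H_B},o)]$. Hence
\begin{equation}\label{cap}
\capa(B)\le1\big/\min_{y\in B}G(o,y),
\end{equation}
with equality for $B=\{o\}$. In particular $\bP(T>r)\ge e^{-r/R}$, and $\sigma>1/2$.

For $\kappa\in[0,1]$ consider the chain which moves like $X$ and, at rate $\kappa$, restarts from a uniform vertex. It is reversible, its kernel is $1+e^{-\kappa u}(p_u-1)$, and its mean hitting times are at most $2\sum_{j\ge1}\lambda_j^{-1}\le4R$. Let $\CC_\kappa(U)$ be the time it takes to cover $U\neq\emptyset$, and let $L$ be its position at that time. Put $\CC_\kappa=\CC_\kappa(V)$, so that $\CC_0=\CC$. Reversing time on $[0,r]$ and using the strong Markov property,
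\begin{equation}\label{rev}
\bP_z(\CC_\kappa(U)\le r)=\bE_\pi\Big[1+e^{-\kappa(r-\CC_\kappa(U))}\big(p_{r-\CC_\kappa(U)}(L,z)-1\big)\,;\ \CC_\kappa(U)\le r\Big].
\end{equation}
Integration against $\phi'(r)\,dr$ yields
\begin{equation}\label{rev2}
\bE_z\phi(\CC_\kappa(U))=\bE_\pi\phi(\CC_\kappa(U))-\bE_\pi\int_0^\infty\phi'(\CC_\kappa(U)+u)\,e^{-\kappa u}\big(p_u(L,z)-1\big)\,du.
\end{equation}

\subsection{Removing the restarts}
Assume Theorem \ref{soup} until the end of Section \ref{s-lower}. Since $\bP(T>r)\ge e^{-r/R}$, it gives $R\le C\sigma$. So $\thit\le C\sigma$, and $\bE e^{\theta\CC_\kappa}<\infty$ for $\theta\le c/\sigma$.

Under $\bP_\pi$, the chain with $\kappa=1$ is a concatenation of independent paths of law $\nu$. Let $n$ be the number of paths needed to cover $V$, and let $\Sigma$ be their total duration. Then $\Sigma$ is $\CC_1$ plus an independent standard exponential. For $|\theta|<1/2$ we have $\bE e^{2\theta T}=\bE(1-2\theta)^{-n}$, while $\bE[e^{2\theta\Sigma}(1-2\theta)^n]\le1$ by optional stopping. By Cauchy--Schwarz, $\bE e^{\theta\CC_1}\le2(\bE e^{2\theta T})^{1/2}$. Therefore
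\begin{equation}\label{one}
\bE e^{\theta(\CC_1-m)}\le C\qquad(|\theta|\le c/\sigma).
\end{equation}
The next two lemmas compare $\CC$ with $\CC_\kappa$. We write $U_s$ for the set of vertices not visited by time $s$.

\begin{lemma}\label{sub}
Let $\phi$ be nondecreasing and $C^2$ on $[0,\infty)$, with $\phi''$ of polynomial growth. Put $\alpha(u)=(1-e^{-\kappa u})(N(u)-1)$. Let $\Psi^\phi(s,z,\emptyset)=\phi(s)$ and, for $U\ne\emptyset$,
\begin{align*}
\Psi^\phi(s,z,U)&=\bE_\pi\Big[\phi(s+\CC_\kappa(U))-\int_0^\infty\phi'(s+\CC_\kappa(U)+u)\big(p_u(L,z)-1-\alpha(u)\big)du\Big],\\
D^\phi(s,U)&=\bE_\pi\int_0^\infty\phi''(s+\CC_\kappa(U)+u)\,\alpha(u)\,du.
\end{align*}
For the chain without restarts, $\Psi^\phi(s,X_s,U_s)-\int_0^sD^\phi(r,U_r)\,dr$, stopped at $\CC$, is a submartingale with initial mean at least $\bE\phi(\CC_\kappa)$. In particular, $\bE\phi(\CC_\kappa)\le\bE\phi(\CC)$ if $\phi$ is convex.
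\end{lemma}

\begin{proof}
Let $z\notin U$, and apply $\partial_s$ plus the generator of $X$ to $\Psi^\phi(\cdot,\cdot,U)$. The terms containing $p_u-1$ form a total derivative in $u$. Since $p_0(L,z)=0$, they cancel $\bE_\pi\phi'(s+\CC_\kappa(U))$, and $D^\phi(s,U)$ remains. Next, by \eqref{rev2},
\[
\Psi^\phi(s,z,U)=\bE_z\phi(s+\CC_\kappa(U))+\sum_{y\in U}\int_0^\infty\!\mu_y(s+u,U)(1-e^{-\kappa u})\big(N(u)-p_u(y,z)\big)du,
\]
where $\mu_y(s,U)=\bE_\pi[\phi'(s+\CC_\kappa(U));L=y]\ge0$. This gives the claim about the initial mean. If $z\in U$, removing $z$ from $U$ leaves the first term unchanged. The term $y=z$ vanishes, and the other $\mu_y$ can only increase. Hence $\Psi^\phi(s,z,U\setminus\{z\})\ge\Psi^\phi(s,z,U)$, and the submartingale property follows.
\end{proof}

\begin{lemma}\label{gain}
We have $\sqrt{\tcov}\le\sqrt{\bE\CC_\kappa}+C\sqrt\kappa$ for $\kappa\in[0,1]$, and $\bE e^{c(\CC-m)/\sigma}\le C$.
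\end{lemma}

\begin{proof}
For $0\le\theta\le c/\sigma$ let $\Lambda=\theta^{-1}\log\bE e^{\theta\CC_\kappa}$, with $\Lambda=\bE\CC_\kappa$ at $\theta=0$. Let $\bQ$ be $\bP_\pi$ tilted by $e^{\theta\CC_\kappa}$, and let $\HH$ be its relative entropy. For $\theta>0$ we have $\partial_\theta\Lambda=\HH/\theta^2$ and $\bQ[\CC_\kappa]=\Lambda+\HH/\theta$. Let $Y_1,Y_2,\dots$ be the positions just before the restarts. They are independent and uniform under $\bP_\pi$. Let $n$ be the number of restarts up to time $\CC_\kappa$. The resolvent identity for the finite chain $(X_s,U_s)$ gives
\[
\partial_\kappa\bE e^{\theta\CC_\kappa}=\bE\int_0^{\CC_\kappa}e^{\theta s}\big(\bE_\pi e^{\theta\CC_\kappa(U)}-\bE_ze^{\theta\CC_\kappa(U)}\big)\Big|_{z=X_s,\,U=U_s}ds.
\]
By \eqref{rev2} and the Markov property at the restarts, it follows that
\begin{equation}\label{dk}
\partial_\kappa\Lambda=-\frac1\kappa\int_0^\infty e^{(\theta-\kappa)u}\,\bQ\Big[\sum_{i\le n}\big(1-p_u(L,Y_i)\big)\Big]du.
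\end{equation}

Fix $u$, put $u'=\min\{u/2,1\}$, and given the path sample $Z$ with density $p_{u'}(L,\cdot)$. Under $\bQ$, the pair (path, $Z$) has entropy at most $\HH+\log N(u')$ relative to $\bP_\pi\otimes\pi$. Let $b=N(u)$ for $u\le2$, and $b=(N(u-1)-1)^2$ for $u>2$. For $\beta>0$, the process
\[
k\mapsto\exp\Big(\beta\sum_{i\le k}\big(1-p_{u-u'}(Z,Y_i)\big)-\tfrac12\beta^2bk\Big)
\]
is a supermartingale under $\bP_\pi\otimes\pi$. For $u\le2$ this follows from $e^{-x}\le1-x+x^2/2$, $x\ge0$, and for $u>2$ from Hoeffding's lemma. The square root of its maximum thus has mean at most $2$. The entropy inequality, optimized over $\beta$, bounds the $\bQ$-expectation in \eqref{dk} by
\[
2\big(b\,\bQ[n]\,(\HH+\log 2N(u'))\big)^{1/2}.
\]
Under $\bQ$, the restart rate in state $(z,U)$ is $\kappa\,\bE_\pi e^{\theta\CC_\kappa(U)}/\bE_ze^{\theta\CC_\kappa(U)}$. By \eqref{rev2} this is at most $\kappa/(1-C\theta R)\le2\kappa$. So $\bQ[n]\le2\kappa\bQ[\CC_\kappa]$, and \eqref{heat} gives
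\[
\sqrt\kappa\,\partial_\kappa\Lambda\ge-C_0\sqrt{(1+\HH)\,\bQ[\CC_\kappa]}.
\]
At $\theta=0$ this is the first claim.

For the second, follow the curve $1/\theta=K_0\sigma(2-\sqrt\kappa)$, with a large constant $K_0\ge16C_0^2$. Using $C_0\sqrt{xy}\le4C_0^2\sigma x+y/(16\sigma)$ and $\sigma>1/2$, we find along it
\[
\sqrt\kappa\,\frac{d\Lambda}{d\kappa}\ge\frac{K_0\sigma\HH}2-C_0\sqrt{(1+\HH)(\Lambda+2K_0\sigma\HH)}\ge-\frac{\Lambda+64C_0^2\sigma^2}{16\sigma}.
\]
By \eqref{one}, $\Lambda\le m+C\sigma$ at $\kappa=1$. Gronwall's inequality gives $\Lambda\le m+C\sigma$ at $\kappa=0$.
\end{proof}

\begin{proof}[Proof of \eqref{tail}]
Apply Lemma \ref{sub} with $\kappa=1$, $\phi(r)=-e^{-\theta r}$ and $\theta=c/\sigma$. By \eqref{heat},
\begin{equation}\label{int}
\int_0^\infty e^{u/2}\big((1-p_u(y,z))_++\alpha(u)\big)du\le C.
\end{equation}
Hence $-\Psi^\phi\ge\frac12\bE_\pi e^{-\theta(s+\CC_1(U))}$, and so $D^\phi\ge C\theta^2\Psi^\phi$. Thus $e^{-C\theta^2s}\Psi^\phi$ is a submartingale up to time $\CC$, and
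\[
\bE e^{-(\theta+C\theta^2)\CC}\le\bE e^{-\theta\CC_1}\le Ce^{-\theta m}.
\]
Since $\theta^2m\le C$, this and Lemma \ref{gain} give $\bE e^{c|\CC-m|/\sigma}\le C$. In particular $|\tcov-m|\le C\sigma$. As $\tcov\ge\bE_\pi H_o=\sum_{j\ge1}\lambda_j^{-1}\ge\log2$, we get $\tcov\asymp m$, and \eqref{tail} follows.
\end{proof}

\section{The lower bound: proof of Theorem \ref{main}}\label{s-lower}

\begin{lemma}\label{anti}
Let $0<\kappa\le1$ and $r\ge1/\kappa$. If $B\neq\emptyset$ and $\capa(B)\le\kappa/20$, then
\[
\bP\big(r-\kappa^{-1}<\CC_\kappa\le r\big)\le\frac C\kappa\sqrt{\frac{\capa(B)\,S}r}\,,\qquad\text{where } S=\log\frac e{\pi(B)}.
\]
\end{lemma}

\begin{proof}
Work under $\bP_\pi$. The restarts cut the path on $[0,r]$ into $k$ pieces, which are exchangeable given $k$. Here $k-1$ is Poisson with mean $\kappa r$. Let $\gamma_1,\gamma_2,\dots$ be independent and uniform in $\Gamma$. On $\{\CC_\kappa>r\}$ let $I$ be the first $i$ such that $\gamma_iB$ is not covered at time $r$. It is dominated by a geometric variable of parameter $\pi(B)$. Let $n_i$ be the number of pieces that hit $\gamma_iB$.

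Since $\bP_\pi(H_B\le s)\le e(1+s)\capa(B)$, a complete piece hits $B$ with probability $\rho\le2e\capa(B)/\kappa$. Fix $\beta>0$. Apply the maximal inequality to the exponential supermartingales of the independent complete pieces, and take a union bound over $i$. This gives $\Xi\ge0$ with $\bP(\Xi>x)\le2e^{-x}$ such that, for all $i$,
\[
\rho(k-1)-n_i\le(\Xi+2\log i)/\beta+\beta\rho k/2.
\]
Divide by $k$, use $\bE k^{-2}\le2(\kappa r)^{-2}$ and Cauchy--Schwarz, and optimize over $\beta$. By exchangeability,
\begin{align*}
\bP(\CC_\kappa>r,\ \text{the last piece misses }\gamma_IB)&=\bE[1-n_I/k\,;\CC_\kappa>r]\\
&\le(1-\rho)\bP(\CC_\kappa>r)+C\sqrt{\rho S/(\kappa r)}.
\end{align*}
The event on the left occurs if the last piece misses the first translate left uncovered by the earlier pieces. Its probability is therefore at least
\[
\int_0^\infty\kappa e^{-\kappa s}\,\bP_\pi(H_B>s)\,\bP(\CC_\kappa>r-s)\,ds.
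\]
The same integral without its last factor equals $1-\rho$. Subtract $(1-\rho)\bP(\CC_\kappa>r)$, and keep only $s\in[1/\kappa,2/\kappa]$, where $\bP_\pi(H_B>s)\ge1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{tight}]
We first show that $\Var(\CC)\ge c\sigma^2$. By Lemma \ref{sub} and approximation,
\begin{equation}\label{plus}
\bE(\CC_\kappa-\tcov)_+\le\sqrt{\Var(\CC)}.
\end{equation}
Since $R\ge1+\frac12\log2$, a path of law $\nu$ misses $o$ and lasts longer than $1/8$ with probability at least $1/8$. So $\bP(\CC_1>r)\ge8^{-8r-1}$, and \eqref{plus} settles the case of bounded $\sigma$. It remains to reach a contradiction from $\Var(\CC)\le\vep\sigma^2$, for a small constant $\vep$ and $\sigma$ large in terms of $\vep$. Let $k$ attain the maximum in \eqref{tstar}.

\smallskip\noindent\emph{Large $k$.} The indices $j\le k$ with $\lambda_j>k$ contribute at most $1$ to $\sum_{j\le k}\lambda_j^{-1}=\log(k+1)$. Hence $v(k)\ge c\log k$. Let $B=\{y:G(o,y)\ge v(k)/2\}$, so that $\capa(B)\le C/\log k$ by \eqref{cap}. For $r=k^{-4}$, \eqref{weyl} gives
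\[
\bE_o\big[v(k)-(G-G_k)(o,X_r)\big]\le k\sum_{j\ge1}(\lambda_jr)^{1/4}\lambda_j^{-2}\le C.
\]
So $\bP_o(X_r\in B)\ge1/2$, and $\pi(B)\ge1/(2N(r))\ge ck^{-6}$. Thus $\capa(B)S\le C$.

Take $\kappa=\vep$. By \eqref{plus} and Lemma \ref{gain}, $\bE|\CC_\kappa-\tcov|\le C\sqrt\vep\,\sigma$. So an interval of length $C\sqrt\vep\,\sigma$ around $\tcov$ carries half of the law of $\CC_\kappa$. If $k\ge k_0(\vep)$, Lemma \ref{anti} bounds its mass by $C(\sqrt\vep+1/(\vep\sigma))$. This is a contradiction for a small absolute $\vep=\vep_0$. Fix $k_0=k_0(\vep_0)$.

\smallskip\noindent\emph{The case $k<k_0$.} Now $\lambda_1\le2k_0$, so $\int\alpha\ge c$ in Lemma \ref{sub} with $\kappa=1$. Let $\theta=a/\sigma\le1/2$, with $a$ a large constant, and write $y=\theta(r-\tcov)$. Define
\[
\psi(r)=e^{y\wedge0}+y_+,\qquad\omega(r)=\tfrac12y_+^2+\tfrac16y_+^3,\qquad\phi=\psi+\omega.
\]
Then $\phi''=\theta^2\psi$ and $0\le\psi'\le\theta\psi$. By \eqref{int}, $D^\phi\ge c\theta^2\Psi^\psi=c\theta^2(\Psi^\phi-\Psi^\omega)$. Let $Y(s)$ be the mean of $\Psi^\phi$ at time $s\wedge\CC$. Lemma \ref{sub}, for $\phi$ and for $\omega$, gives $Y\le\bE\phi(\CC)$ and
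\[
Y'(s)\ge c\theta^2(Y(s)-\eta)\quad(s\le\tcov/2),\qquad\eta:=\bE\omega(\CC)+\bP(\CC\le\tcov/2).
\]
Also $Y(0)\ge\phi(\bE\CC_1)\ge e^{-Ca}$, by Lemma \ref{gain}. Hence $\bE\phi(\CC)\ge e^{ca^2}(e^{-Ca}-\eta)$. For fixed $a$, \eqref{tail} shows that $\eta\to0$ and $\bE\phi(\CC)\to1$ as $\vep\to0$, uniformly over the chain. This is a contradiction when $a$ is large.

\smallskip
Together with \eqref{tail}, this proves $\Var(\CC)\asymp\sigma^2\asymp\tcov$. By \eqref{tail} and the Paley--Zygmund inequality, two independent copies of $\CC$ differ by at least $c\sigma$, and are both at most $C\sigma^2$, with probability at least $c$. So $\Var(\sqrt\CC)\ge c$, and no centering gives tightness on a scale $o(\sigma)$. Finally, $|\sqrt\CC-\sqrt{\tcov}|\le|\CC-\tcov|/\sqrt{\tcov}$ gives $\Var(\sqrt\CC)\le C$.
\end{proof}

\section{Concentration: auxiliary lemmas and proof of Theorem \ref{soup}}\label{s-main}

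Write $G(A,A')$ for the maximum of $G$ on $A\times A'$, and set
\[
B^{[g]}=B\cup\{y:G(B,\{y\})>g\}.
\]
Let $d\gamma$ be the uniform probability measure on $\Gamma$. For $B\ni o$ put
\[
\langle A:B\rangle=\frac1{\pi(B)}\int\one\{\gamma B\cap A\ne\emptyset\}\,d\gamma\ \ge\ \frac{\pi(A)}{\pi(B)}.
\]
Each vertex lies in $\gamma B$ for a set of $\gamma$ of measure $\pi(B)$. Apply this to a last covered vertex of $A\neq\emptyset$. For nondecreasing $f\ge0$ and a $\Gamma$-invariant event $E$, it gives the union bound
\begin{equation}\label{union}
\bE[f(T(A));E]\le\langle A:B\rangle\,\bE[f(T(B));E].
\end{equation}

The first lemma provides nested sets which play the role of the subtrees of a tree. The variances $v_j$ may grow arbitrarily fast.

\begin{lemma}\label{cells}
Let $K\ge4$ and $\ell\ge\ell_0(K)$. There are $J\ge0$, sets $V=B_0\supset B_1\supset\dots\supset B_J\ni o$, and numbers $g_1,\dots,g_{J+1}$ and $v_1,\dots,v_J$, such that $2\ell\le g_1\le2K^2\ell$, $g_{J+1}\ge R$, and for $1\le j\le J$:
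\begin{enumerate}
\item[(a)] $v_j\ge g_j/2$ and $g_{j+1}=2Kv_j$;
\item[(b)] $\capa(B_j)\le2/v_j$ and $\pi(B_j)\le Ce^{-cv_j}$;
\item[(c)] $\langle B_j^{[h]}:B_j\rangle\le C(1+v_j/h)^C$ for all $h\ge g_j$;
\item[(d)] $\{\gamma:G(B_j,\gamma B_j)>2v_j/K\}$ has measure at most $e^{-S_j}$, where $S_j\ge cv_j/K^2$. If $g_j\le2v_j/K$, then $S_j=0.9\log(1/\pi(B_j))$.
\end{enumerate}
\end{lemma}

Set $h_j=\max\{g_j,2v_j/K\}$, $O_0=V$ and $O_j=B_j^{[g_j]}$. The next lemma says that each $O_j$, $j\ge1$, is covered well before time $m$. It fixes $K$ as an absolute constant.

\begin{lemma}\label{rare}
There are absolute constants $K$, $\ell_0$ and $c_2\in(0,1]$ such that, for $\ell\ge\ell_0$ and $1\le j\le J$, we have $c_2v_j\le\sigma$ and
\begin{equation}\label{rare1}
\bP\big(T(O_j)>m-c_2\sigma v_j\big)\le e^{-c_2v_j}.
\end{equation}
If $h_j>g_j$, and $A\subset B_j$, $A'\subset O_j$ satisfy $G(A,A')\le h_j$, then
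\begin{equation}\label{rare2}
\bP\big(T(A)\wedge T(A')>m-c_2\sigma v_j\big)\le\pi(B_j)^{6/5}.
\end{equation}
\end{lemma}

Let $(\FF_s)$ be the filtration of the Poisson process, and fix $t>0$. An event is \emph{increasing} if it is preserved when paths are added. The \emph{weight} with parameters $\theta>0$ and $\bar t>t$ is the function
\begin{equation}\label{weight}
f(r)=\big(e^{\theta(r\wedge\bar t-t)}-1\big)_+\,,\qquad\text{for which}\quad f'(r)\le\theta\big(f(r)+\one_{\{r>t\}}\big).
\end{equation}
A \emph{$\zeta$-test} is a monotone Lipschitz function $\phi:[0,\infty)\to(0,1]$ which is constant on $[t,\infty)$ and satisfies $|\phi'|\le\zeta\phi$. Given $B\subset V$ and $u\in[0,t]$, we write $T^\flat$ for cover times computed without the paths that hit $B$ and arrive during $(t-u,t]$.

The third lemma bounds the effect that a weight on one set has on the covering of another.

\begin{lemma}\label{cor}
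Let $E\in\FF_t$ be increasing, $F=f(T(A))\one_E$, and
\[
\tau=\inf\big\{s:\bP(T(A)>t,E\mid\FF_s)>\bE[F\mid\FF_s]\big\}.
\]
Let $\phi$ be a $\zeta$-test which is constant on $[0,t_-]$. Let $A'\subset V$, $g>0$ and $D=6g\theta\zeta t$. Consider either of the following settings.
\begin{enumerate}
\item[(i)] $A\subset B$, $G(B,A')\le g$, $u\capa(B)\le\theta t$, $T'=T^\flat(A')$ and $\eta=0$.
\item[(ii)] $B'\neq\emptyset$ is arbitrary, $T'=T(A')$ and
\[
\eta=\frac{\sup f}{\pi(B')}\int\bP\big(T(A\cap\gamma B')>t,\ T(A'\cap\gamma (B')^{[g]})>t_-\big)\,d\gamma.
\]
\end{enumerate}
If $\phi$ is nondecreasing, then
\begin{equation}\label{up}
\bE[F\phi(T');\tau>t]\le e^{D}\big(\bE F\;\bE\phi(T(A'))+\eta\big).
\end{equation}
If $\phi$ is nonincreasing and $g\zeta\le1/2$, then
\begin{equation}\label{down}
\bE[F\phi(T');\tau>t]\ge e^{-2D}\,\bE F\;\bE\phi(T(A'))-2\eta-\bP(T(A)>t,E).
\end{equation}
\end{lemma}

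The last lemma turns the small capacity of $B$ into a gain.

\begin{lemma}\label{ext}
Let $\capa(B)\le2/v$, $\vep>0$, $\mu=1+\vep v/2$ and $u=t-t/\mu$. Let $f$ and $\tilde f$ be the weights with parameters $(\theta,\bar t)$ and $(\theta+\vep,\mu\bar t)$. Let $W$ be a random set independent of the paths, and put $E^\flat=\{T^\flat(W)\le t\}$. If
\begin{equation}\label{exthyp}
4\theta\bar t\;\bP(T(B)>t,E^\flat)\le\vep t\;\bE[f(T(B));E^\flat],
\end{equation}
then $\bE[\tilde f(T(B));T(W)\le t]\ge e^{\vep^2vt/8}\,\bE[f(T(B));E^\flat]$.
\end{lemma}

These lemmas exclude flat stretches in the distribution function of $T$.

\begin{proposition}\label{key}
Let $c_3=c_2/4$. There are absolute constants $\delta>0$ and $\ell_0$ such that, if $\ell_0\le\ell\le\sigma$ and $|t-m|\le c_3\sigma\ell$, the inequalities
\begin{equation}\label{flat}
\bP(T\le t-c_3\sigma\ell)\ge e^{-\delta\ell},\qquad\bP(T>t+c_3\sigma\ell)\ge e^{-\delta\ell}
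\end{equation}
do not both hold.
\end{proposition}

\begin{proof}
We choose a small constant $\vartheta$, then $\delta$ small in terms of $\vartheta$, and then $\ell_0$ large. Assume \eqref{flat}, and take the sets of Lemma \ref{cells}. Note that $3m/4\le t\le5m/4$ and $v_j\ge4^{j-1}\ell$. By Lemma \ref{cells}(c) and $B_{j+1}\subset B_j$, there is an absolute constant $q\ge1$ with
\begin{equation}\label{q}
\pi\big(B_{j+1}^{[h_{j+1}]}\big)\le q\,\pi(B_{j+1}),\qquad\langle B_j:B_{j+1}\rangle\le q\,\frac{\pi(B_j)}{\pi(B_{j+1})}\qquad(0\le j<J).
\end{equation}
Put $v_0=\ell$, $\vep_0=0$, and $\vep_j=2^{-j}\vartheta/\sigma$ for $j\ge1$. Let $\mu_j=1+\vep_jv_j/2$, and let $f_j$ be the weight with parameters $(\theta_j,\bar t_j)$, where
\[
\theta_0=\vartheta/\sigma,\quad\theta_{j+1}=\theta_j+\vep_j,\qquad\bar t_0=t+c_3\sigma\ell,\quad\bar t_{j+1}=\mu_j\bar t_j.
\]
Since $c_2v_j\le\sigma$, we have $\theta_j\le2\vartheta/\sigma$, $\bar t_j\le2t$ and $\sup f_j\le e^{C\vartheta v_j}$.

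We construct, for $0\le j\le J$, increasing events $E_j\in\FF_t$ such that
\begin{equation}\label{ind}
\bP(T(B_j)>t,E_j)\le q\,\pi(B_j),\qquad\bE[f_j(T(B_j));E_j]\ge L_j\,\pi(B_j),
\end{equation}
where $L_0=e^{20\delta\ell}$ and $L_j=2^je^{10\delta\ell}$ for $j\ge1$. The events may depend on auxiliary randomness independent of the paths, on which we condition when using Lemma \ref{cor}. For $j=0$ take the sure event, since $\bE f_0(T)\ge e^{-\delta\ell}(e^{\vartheta c_3\ell}-1)$ by \eqref{flat}. Now suppose that \eqref{ind} holds for some $j\le J$, and write $B=B_j$.

\smallskip\noindent\emph{Step 1: a sparse random set.}
If $j<J$, write $B'=B_{j+1}$ and $u=t-t/\mu_j$. Sample an independent Poisson process $\Pi$ on $\Gamma$ of intensity $d\gamma/(q\pi(B'))$, and set
\[
W=\bigcup_{\gamma\in\Pi}\gamma B',\qquad A=B\setminus\bigcup_{\gamma\in\Pi}\gamma(B')^{[h_{j+1}]}.
\]
Then $G(A,W)\le h_{j+1}$. By \eqref{q}, each vertex of $B$ lies in $A$ with probability at least $1/e$. If $j=J$, take $W=V$, $A=B$, $u=0$ and $h_{J+1}=g_{J+1}$. The same two statements hold, because $G\le R$.

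In both cases $F=f_j(T(A))\one_{E_j}$ satisfies $\bE F\ge L_j\pi(B)/e$. Also $u\capa(B)\le\vep_jt\le\theta_jt$ and $u\le c_3\sigma v_j$.

\smallskip\noindent\emph{Step 2: covering $W$.}
Let $E^\flat=\{T^\flat(W)\le t\}$. We claim that
\begin{equation}\label{step2}
\bE[f_j(T(B));E^\flat]\ge e^{-3\delta\ell}L_j\,\pi(B).
\end{equation}
The sets $A_i=O_i\setminus O_{i+1}$ for $0\le i<j$, together with $A_j=O_j\cap W$, cover $W$. Put $T_i=T^\flat(A_i)$ and $t_i=t$ for $i<j$. Put $T_j=T(A_j)$ and $t_j=t-u$. Then $E^\flat$ holds if $T_i\le t_i$ for all $i\le j$.

We use tests which are exponential on one interval and constant on either side of it. The test $\phi_0$ decreases from $1$ to $e^{-2\delta\ell}$ on $[t-c_3\sigma\ell,t]$, so $\zeta_0=2\delta/(c_3\sigma)$. For $i\ge1$, the test $\phi_i$ increases from $e^{-c_3v_i}$ to $1$ on $[t_i-c_3\sigma v_i,t_i]$, so $\zeta_i=1/\sigma$. As $t_0=t$ in all cases,
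\begin{equation}\label{indic}
\one_{E^\flat}\ge\phi_0(T_0)-e^{-2\delta\ell}-\sum_{i=1}^j\phi_i(T_i).
\end{equation}
The $i$-th interval starts after $m-c_2\sigma v_i$. So \eqref{flat} and \eqref{rare1} give, whatever $W$ is,
\[
\bE\phi_0(T(A_0))\ge e^{-\delta\ell},\qquad\bE\phi_i(T(A_i))\le2e^{-c_3v_i}\quad(i\ge1).
\]
Apply Lemma \ref{cor} to $A_i$ and $\phi_i$ with $g=g_{i+1}$. For small $\vartheta$ and $\delta$, the corresponding constants satisfy
\[
g_1\zeta_0\le\tfrac12,\qquad2D_0\le C\vartheta\delta\ell\le\tfrac12\delta\ell,\qquad D_i\le C\vartheta v_i\le\tfrac12c_3v_i\quad(i\ge1).
\]
For $i<j$ we are in setting (i), since $B\subset B_{i+1}$. For $i=j$ and $h_{j+1}=g_{j+1}$, we use setting (i) with $(A,0)$ in place of $(B,u)$. For $i=j$ and $h_{j+1}>g_{j+1}$, we use setting (ii). There \eqref{rare2}, \eqref{q} and Lemma \ref{cells}(b) give
\[
2e^{D_j}\eta\le2q\,e^{C\vartheta v_j}\,\pi(B)\,\pi(B')^{1/5}\le\pi(B).
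\]
The stopping time $\tau$ is the same for all $i$. Multiplying \eqref{indic} by $F\one_{\{\tau>t\}}$, we obtain
\[
\bE[F;E^\flat]\ge\Big(e^{-3\delta\ell/2}-e^{-2\delta\ell}-2\sum_{i=1}^je^{-c_3v_i/2}\Big)\bE F-(q+1)\pi(B).
\]
This implies \eqref{step2}.

If $j=J$, then $E^\flat=\{T\le t\}$ and the left side of \eqref{step2} is zero. This is the desired contradiction. It remains to complete the induction when $j<J$.

\smallskip\noindent\emph{Step 3: passing to $B'$.}
Let $E_{j+1}=\{T(W)\le t\}$. It is increasing and $\Gamma$-invariant, and it contains $E^\flat$. Let $Y$ be the measure of $\{\gamma:T(\gamma B')>t\}$. By invariance and the definition of $\Pi$,
\[
\bP(T(B')>t,E_{j+1})=\bE\big[Ye^{-Y/(q\pi(B'))}\big]\le q\,\pi(B').
\]
This is the first half of \eqref{ind}. With \eqref{union} and \eqref{q}, it also gives $\bP(T(B)>t,E^\flat)\le q^2\pi(B)$.

Let $j\ge1$. The last bound and \eqref{step2} imply \eqref{exthyp} for $\vep=\vep_j$, because $\theta_j\bar t_j\le2^{j+2}\vep_jt$. Moreover $\vep_j^2v_jt/8\ge\vartheta^2\ell/50$. By \eqref{union}, \eqref{q} and Lemma \ref{ext},
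\[
\frac{\bE[f_{j+1}(T(B'));E_{j+1}]}{\pi(B')}\ge\frac{\bE[f_{j+1}(T(B));E_{j+1}]}{q\,\pi(B)}\ge\frac1q\,e^{\vartheta^2\ell/50-3\delta\ell}L_j\ge L_{j+1},
\]
provided $\delta\le\vartheta^2/200$. For $j=0$ we have $f_1=f_0$, and the same bound holds without the term $\vartheta^2\ell/50$. This suffices, by the choice of $L_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{soup}]
For $t=m\pm c_3\sigma\ell$, one of the probabilities in \eqref{flat} equals $1/2$. Hence
\[
\bP(|T-m|>2c_3\sigma\ell)\le2e^{-\delta\ell}\qquad(\ell_0\le\ell\le\sigma).
\]
This proves the theorem for $x\le\sigma$, which includes the whole lower tail. It also gives $\bP(T>2m)\le e^{-c\sigma}$, a bound which is trivial if $\sigma<\ell_0$. The range $x>\sigma$ then follows from $\bP(T>2km)\le\bP(T>2m)^k$.
\end{proof}

\section{Correlations and dilations: proofs of Lemmas \ref{rare}--\ref{ext}}\label{s-cor}

\subsection{Two sets: proof of Lemma \ref{cor}}
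Let $\chi(U)=\nu(U\subset w)$ for $U\ne\emptyset$, and $\chi(\emptyset)=0$. Integrating \eqref{rev} with $\kappa=0$ against $e^{-r}dr$ shows that, for a path started at $z$,
\[
\bP_z(U\subset w)=\bE_\pi\big[e^{-\CC_0(U)}G(L,z)\big]\le G(U,\{z\})\,\chi(U).
\]
In the same way $\bP_z(w\cap B\ne\emptyset)\le G(B,\{z\})\capa(B)$. Let $w^U$ be the set visited by $w$ strictly before it finishes covering $U$. Let $U,U'$ be nonempty with $G(U,U')\le g$. The strong Markov property at the first time one of them is covered gives
\begin{equation}\label{path}
\nu(U\cup U'\subset w)\le g\,\nu\big[\one_{\{U\subset w\}}\chi(U'\setminus w^U)+\one_{\{U'\subset w\}}\chi(U\setminus w^{U'})\big].
\end{equation}
The sets need not be disjoint. The same holds when covering $U$ is replaced by hitting $B$, with $\capa(B)$ in place of $\chi(U\setminus w^{U'})$.

Fix $s\le t$. For $U\subset V$ and $r\ge s$, let $U(r)$ be the part of $U$ missed by the paths arriving in $(s,r]$. Let $T_s(U)$ be the first $r\ge s$ with $U(r)=\emptyset$. Put
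\[
f_s(U)=\bE[f(T_s(U))\one_E\mid\FF_s],\qquad\phi_s(U)=\bE\phi(T_s(U)).
\]
Their changes when a path $w$ is removed from $U$ are
\begin{equation}\label{layers}
\begin{aligned}
a(U,w)&:=f_s(U)-f_s(U\setminus w)=\int_t^\infty f'(r)\,\bP(\emptyset\ne U(r)\subset w,\,E\mid\FF_s)\,dr,\\
a'(U,w)&:=|\phi_s(U)-\phi_s(U\setminus w)|=\int_s^t|\phi'(r)|\,\bP(\emptyset\ne U(r)\subset w)\,dr.
\end{aligned}
\end{equation}
The set $U(r)$ jumps to $\emptyset$ at rate $\chi(U(r))$, and $E\in\FF_t$. So for $U\neq\emptyset$,
\begin{equation}\label{rate}
\nu[a(U,w)]=\bE[f'(T_s(U))\one_E\mid\FF_s],\qquad\nu[a'(U,w)]=\bE|\phi'(T_s(U))|\le\zeta\phi_s(U).
\end{equation}

Now let $U$ and $U'$ be the parts of $A$ and $A'$ uncovered at time $s$. In setting (i), the paths omitted from $T^\flat$ are not used in defining $U'$. Then $M_s=f_s(U)=\bE[F\mid\FF_s]$ is a martingale. Let $Z_s=\phi_s(U')$ for $s<T'$, and $Z_s=\phi(T')$ afterwards. Then $Z_0=\bE\phi(T(A'))$ and $Z_t=\phi(T')$. Write $a=a(U,w)$ and $a'=a'(U',w)$. For $s<\tau$, \eqref{weight} and \eqref{rate} give $\nu[a(U'',w)]\le2\theta M_s$ for every $U''\subset U$.

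Use \eqref{layers} with two independent copies of the future to write $aa'$ as an average over pairs $(U(r),U'(r'))$. Apply \eqref{path} to the pairs with $G(U(r),U'(r'))\le g$, and let $e_s$ be the contribution of the other pairs to $\nu[aa']$. In each of the two terms of \eqref{path}, integrate first over the set that appears inside $\chi$, using \eqref{rate}. For $s<\tau$ this gives
\[
\nu[aa']\le g\zeta\,\nu\big[a\,\max\{Z_s,\phi_s(U'\setminus w)\}\big]+2g\theta M_s\,\nu[a']+e_s
\]
when $U'\neq\emptyset$; otherwise $a'=0$. If $\phi$ is nondecreasing, the maximum is $Z_s$, and
\begin{equation}\label{drift}
\nu[aa']\le4g\theta\zeta M_sZ_s+e_s.
\end{equation}
If $\phi$ is nonincreasing, the maximum is $Z_s+a'$. Since $g\zeta\le1/2$, \eqref{drift} then holds with its right side doubled. In setting (i), the hitting version of \eqref{path} similarly gives
\begin{equation}\label{drift2}
\nu\big[\one_{\{w\cap B\neq\emptyset\}}a'\big]\le2g\zeta\capa(B)Z_s,
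\end{equation}
again doubled for nonincreasing $\phi$.

In setting (i), $e_s=0$. In setting (ii), a pair counted in $e_s$ contains $x\in U(r)$ and $y\in U'(r')$ with $G(x,y)>g$. For a set of $\gamma$ of measure $\pi(B')$ we have $x\in\gamma B'$, and then $y\in\gamma(B')^{[g]}$. Dropping the event $E$, we get
\[
e_s\le\frac1{\pi(B')}\int\nu[a_\gamma a'_\gamma]\,d\gamma.
\]
Here $a_\gamma$ and $a'_\gamma$ are the absolute jumps caused by $w$ in the Doob martingales of $f(T(A\cap\gamma B'))$ and $|\phi(T(A'\cap\gamma(B')^{[g]}))-\phi(0)|$. Both martingales jump only downwards. So $\bE\int_0^\infty\nu[a_\gamma a'_\gamma]\,ds$ is the covariance of these two nonnegative variables, which is at most the mean of their product. Thus $\bE\int_0^te_s\,ds\le\eta$.

Since $E$ is increasing, the arrival of $w$ changes $M$ by at least $-a$. It changes $Z$ by $-a'$ if $\phi$ is nondecreasing, and by $a'$ otherwise, unless $w$ is omitted. Without omissions $Z$ would be a martingale. Hence, for nondecreasing $\phi$, the drift of $MZ$ is at most $\nu[aa']$, plus the left side of \eqref{drift2} while paths are being omitted. For nonincreasing $\phi$, it is at least minus this quantity. The coefficients of $M_sZ_s$ in the resulting bounds integrate over $[0,t]$ to at most $D$ and $2D$, respectively. By Gronwall's inequality,
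\[
\bE[(MZ)_{t\wedge\tau}]\le e^D(M_0Z_0+\eta),\qquad\text{respectively}\qquad\bE[(MZ)_{t\wedge\tau}]\ge e^{-2D}M_0Z_0-2\eta.
\]
The first bound gives \eqref{up}. The second gives \eqref{down}, because $Z\le1$ and $\bE[M_\tau;\tau\le t]\le\bP(T(A)>t,E)$. \qed

\medskip
The same proof applies with a nondecreasing test in place of $f$, with no event $E$ and no stopping. It shows that for $\psi(s)=\min\{1,e^{\zeta(s-r)}\}$,
\begin{equation}\label{two}
\bE\big[\psi(T(A))\psi(T(A'))\big]\le e^{2\zeta^2r\,G(A,A')}\;\bE\psi(T(A))\;\bE\psi(T(A')).
\end{equation}

\subsection{Small sets are covered early: proof of Lemma \ref{rare}}
Write $B,v,S$ for $B_j,v_j,S_j$, and put $g=2v/K$ and $x=c_1\sqrt{vS}$. We claim that for a small absolute constant $c_1$, then for $K$ large, and then for $\ell$ large,
\begin{equation}\label{claim}
\bP\big(\sqrt{T(B)}\ge\sigma-x\big)\le e^{-3S/4}.
\end{equation}
Suppose not. Whether $B$ is covered at time $r$ depends on a Poisson number, of mean $r\capa(B)$, of independent paths. Let $\Lambda$ be the likelihood ratio for raising this mean to $r'\capa(B)$, where $r'=\mu r\ge r$. Then
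\[
\log\bE\Lambda^{-19}=r\capa(B)\big(\mu^{-19}-1+19(\mu-1)\big)\le C\capa(B)(\sqrt{r'}-\sqrt r)^2.
\]
By H\"older's inequality,
\[
\bP(T(B)>r')\ge\bP(T(B)>r)^{20/19}\exp\big(-C\capa(B)(\sqrt{r'}-\sqrt r)^2\big),
\]
and this extends to $r=0$ by continuity. Take $r=(\sigma-x)_+^2$ and $r'=(\sigma+x)^2$. As $\capa(B)\le2/v$, we get $\bP(T(B)\ge(\sigma+x)^2)\ge e^{-0.8S}$ for small $c_1$.

By Lemma \ref{cells}(d), a greedy choice gives a family of at least $e^S$ translates of $B$, with $G\le g$ between any two. Call $(k,a,r)$ \emph{valid} if the union of any $k$ members has cover time at least $r$ with probability at least $e^{-a}$. Thus $(1,0.8S,(\sigma+x)^2)$ is valid.

Given a valid triple with $a\ge200$, take $n=\lceil100e^a\rceil\le e^{1.03a}$ disjoint groups of $k$ members, with unions $A_1,\dots,A_n$. Let $Y$ be the average of the variables $\psi(T(A_i))/\bE\psi(T(A_i))$. By \eqref{two},
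\[
\bE Y=1,\qquad\bE Y^2\le e^{2\zeta^2rg}+0.01.
\]
On $\{Y\ge1/2\}$, some $T(A_i)$ is at least $r-(a+1)/\zeta$. Choose $\zeta$ so that $2\zeta^2rg=a/100$. The Paley--Zygmund inequality then shows that $(nk,\max\{a/50,200\},\tilde r)$ is valid, where $\sqrt{\tilde r}=\sqrt r-C\sqrt{ga}$. Repeat this until $a=200$. Then make one more step with $2\zeta^2rg=0.01$, for which Chebyshev's inequality gives $\bP(Y\ge1/2)\ge0.9$.

In total we have used at most $e^{0.9S+C}\le e^S$ translates. We have lowered $\sqrt r$ by at most $C\sqrt{gS}$, which is less than $x$ for large $K$. So $\bP(T>m)\ge0.9$, a contradiction. This proves \eqref{claim}.

In particular $x<\sigma$, and $\bP(T(B)>m-\sigma x)\le e^{-3S/4}$. Recall that $S\ge cv/K^2$, and that $\langle O_j:B\rangle\le Cv^C$ by Lemma \ref{cells}(c). Choose $c_2$ so that $c_2v\le\frac12\min\{x,S\}$. Then $c_2v\le\sigma$, and \eqref{rare1} follows from \eqref{union}.

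For \eqref{rare2}, we have $h_j=g$ and $e^{-S}=\pi(B)^{0.9}$. Use \eqref{two} with $r=m-\sigma x/2$ and $\zeta=2S/(\sigma x)$. Then $\bE\psi(T(B))\le2e^{-3S/4}$, while $2\zeta^2rg\le16S/(c_1^2K)\le S/10$. By \eqref{union}, the probability in \eqref{rare2} is at most $Cv^Ce^{-1.4S}\le\pi(B)^{6/5}$. \qed

\subsection{Slowing down: proof of Lemma \ref{ext}}
Let $b=\capa(B)$ and $\bar T=T(B)\wedge\bar t$. Let $n$ be the number of paths hitting $B$ that arrive by time $\bar T$. For $\lambda>0$, let $\mathsf D_\lambda$ multiply the arrival times of the paths hitting $B$ by $\lambda$, leaving the other paths unchanged. Under the density
\[
\Lambda_\lambda=\lambda^ne^{-b(\lambda-1)\bar T},
\]
the paths hitting $B$ arrive at rate $\lambda b$ until the stopping time $\bar T$. After applying $\mathsf D_\lambda$, they therefore have their original law until time $\lambda\bar T$.

For $\lambda<1$, the map $\mathsf D_\lambda$ preserves $E^\flat$. Hence
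\[
\bE[f(\bar T);E^\flat]\ge\bE[f(T(B)\wedge\lambda\bar t);E^\flat]\ge\bE[f(\lambda\bar T)\Lambda_\lambda;E^\flat],
\]
with equality at $\lambda=1$. So the left derivative of the right side at $\lambda=1$ is nonnegative. Let $\bQ$ be the probability measure with density proportional to $f(\bar T)\one_{E^\flat}$. Under it, $t\le\bar T\le\bar t$. By \eqref{weight} and \eqref{exthyp}, the sign of the derivative gives
\[
\bQ[n]\ge(b-\theta-\vep/4)\,\bQ[\bar T].
\]
Next, $\mathsf D_\mu$ maps $E^\flat$ into $\{T(W)\le t\}$, since $\mu(t-u)=t$. Put $y=\mu-1$. Then $by\le\vep$, and $\tilde f(\mu\bar T)\ge e^{(\theta+\vep)y\bar T}f(\bar T)$. By Jensen's inequality and $y-y^2/2\le\log\mu\le y$,
\begin{align*}
\log\frac{\bE[\tilde f(T(B));T(W)\le t]}{\bE[f(T(B));E^\flat]}&\ge\bQ\big[(\theta+\vep-b)y\bar T+n\log\mu\big]\\
&\ge\Big(\frac{3\vep y}4-\frac{by^2}2\Big)\bQ[\bar T]\ge\frac{\vep yt}4=\frac{\vep^2vt}8.
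\end{align*}
This proves the lemma. \qed

\section{The nested sets: proof of Lemma \ref{cells}}\label{s-cell}

Let
\[
\Delta(\kappa)=\kappa v'(\kappa)=\kappa\sum_{i\ge0}(\lambda_i+\kappa)^{-2}=\kappa\|G_\kappa(o,\cdot)\|_2^2.
\]
The function $v$ increases continuously from $0$ to $R$. Start with $g_1=2\ell$, and stop as soon as $g_j\ge2R$. If $g_j<2R$, define $\kappa_j'$ by $v(\kappa'_j)=g_j/2$, and let $\kappa_j$ maximize $\kappa^{-1/4}\Delta(\kappa)$ over $\kappa\ge\kappa'_j$. Put $v_j=v(2\kappa_j)$ and $g_{j+1}=2Kv_j$. Then (a) holds, and $\kappa_{j+1}\ge2\kappa_j$. Define
\begin{gather*}
d_j(x,y)=\frac{\|G_{\kappa_j}(x,\cdot)-G_{\kappa_j}(y,\cdot)\|_2}{\|G_{\kappa_j}(o,\cdot)\|_2},\\
B_j=B_{j-1}\cap\{y:d_j(o,y)\le1,\ G(o,y)\ge v_j/2\}.
\end{gather*}

\smallskip\noindent\emph{Proof of (b).} The capacity bound is \eqref{cap}. By \eqref{vk}, $\kappa=e^{cv_j}$ has $v(\kappa)\le v_j/4$, so $G_\kappa(o,\cdot)\ge v_j/4$ on $B_j$. This function has mean $1/\kappa$, and Markov's inequality gives the bound on $\pi(B_j)$.

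\smallskip\noindent\emph{Lower bounds on volume.} Drop the index $j$, and write $\Delta=\Delta(\kappa)$. By construction,
\begin{equation}\label{dom}
\Delta(k)\le(k/\kappa)^{1/4}\Delta\quad(k\ge\kappa'),\qquad\Delta\le2\big(v(2\kappa)-v(\kappa)\big)\le2v.
\end{equation}
Let $0<\kappa r<1$. The sum $\sum_i(\lambda_i+\kappa)^{-1}(\lambda_i+1/r)^{-1}$ is the average of $\Delta(k)/k$ over $k\in[\kappa,1/r]$. By \eqref{dom} it is at most $4(\kappa r)^{3/4}\Delta/\kappa$. Since $1-e^{-\lambda r}\le2\lambda/(\lambda+1/r)$, we deduce that
\begin{align}
\bE_o\,d(o,X_r)^2&=\frac{2\kappa}\Delta\sum_i\frac{1-e^{-\lambda_ir}}{(\lambda_i+\kappa)^2}\le C(\kappa r)^{3/4},\label{move}\\
\bE_o\big[v-(G-G_{2\kappa})(o,X_r)\big]&=\sum_i\frac{(2\kappa-1)(1-e^{-\lambda_ir})}{(\lambda_i+1)(\lambda_i+2\kappa)}\le Cv(\kappa r)^{3/4}.\label{move2}
\end{align}
Also $e^{-x}\le C(1+x)^{-2}$ for $x\ge0$, so
\begin{equation}\label{Nr}
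N(r)\le C\Delta(1/r)/r\le C\kappa\Delta\,(\kappa r)^{-5/4}.
\end{equation}
Apply Markov's inequality to \eqref{move} and \eqref{move2} at all levels up to $j$. The scales grow geometrically, so $\bP_o(X_r\in B)\ge1/2$ for $r=c/\kappa$. Now $\bP_o(X_r\in A)\le N(r)\pi(A)$ for every set $A$. Hence
\begin{equation}\label{vol}
\pi(B)\ge\frac c{\kappa\Delta},\qquad\text{and likewise}\qquad\pi\{y:d(o,y)\le\epsilon\}\ge\frac{c\,\epsilon^C}{\kappa\Delta}\quad(0<\epsilon\le1).
\end{equation}

\smallskip\noindent\emph{Proof of (c).} Let $\rho=\min\{1,h/v\}$, so that $h\ge\rho\Delta/2$. Put $\eta=c\rho^4$ with $c$ small, and set
\[
\kappa_-=\max\{\kappa',\eta\kappa\},\qquad\kappa_+=\kappa/\eta,\qquad\KK=G_{\kappa_-}^2,
\]
the square being a composition of kernels. We first show that
\begin{equation}\label{link}
d(x,y)\le1\ \text{ or }\ G(x,y)>h\qquad\Longrightarrow\qquad\KK(x,y)\ge c\rho^5\Delta/\kappa.
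\end{equation}
If $d(x,y)\le1$, then $\KK(x,y)\ge G_\kappa^2(x,y)\ge\Delta/(2\kappa)$. If $d(x,y)>1$, every vertex is at distance more than $1/2$ from $x$ or from $y$. By the semigroup property, \eqref{move} and \eqref{Nr},
\[
p_{2r}(x,y)\le2N(r)\,\bP_o\big(d(o,X_r)>\tfrac12\big)\le C\kappa\Delta\,(\kappa r)^{-1/2}\qquad(\kappa r<1).
\]
For $\kappa r\ge1$ we have $p_{2r}\le N(1/\kappa)\le C\kappa\Delta$. So $G_{\kappa_+}(x,y)\le C\eta^{1/2}\Delta\le h/8$. By \eqref{vk} and \eqref{dom}, $G-G_{\kappa_-}\le g/2+4\eta^{1/4}\Delta\le5h/8$. If $G(x,y)>h$, the resolvent identity therefore gives
\[
h/4\le(G_{\kappa_-}-G_{\kappa_+})(x,y)\le\kappa_+\KK(x,y).
\]
This proves \eqref{link}.

By the spectral theorem and Cauchy--Schwarz, $|\KK(x,y)-\KK(x',y)|\le\eta^{-2}(\Delta/\kappa)\,d(x,x')$. So the conclusion of \eqref{link} survives, with a smaller constant, when $x$ and $y$ are each moved by $d$-distance at most $c\rho^{13}$.

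Suppose that $\gamma B$ meets $B^{[h]}$. Then there are $x\in B$ and $y\in\gamma B$ such that \eqref{link} applies to each of the pairs $(o,x)$, $(x,y)$ and $(y,\gamma o)$. Integrate over the small balls around $x$ and $y$, and use \eqref{vol}. This gives
\[
\KK^3(o,\gamma o)\ge c\rho^C(\Delta/\kappa)^3(\kappa\Delta)^{-2}=c\rho^C\Delta\kappa^{-5}.
\]
The nonnegative function $\KK^3(o,\cdot)$ has mean $\kappa_-^{-6}\le(\eta\kappa)^{-6}$. By Markov's inequality and \eqref{vol}, such $\gamma$ have measure at most $C\rho^{-C}/(\kappa\Delta)\le C\rho^{-C}\pi(B)$. This is (c).

\smallskip\noindent\emph{Proof of (d).} By (b) and (c), for large $\ell$ the set $\{\gamma:G(B_j,\gamma B_j)>g_j\}$ has measure at most
\[
Cv_j^C\pi(B_j)\le\pi(B_j)^{0.9}\le e^{-cv_j}.
\]
This proves (d) when $g_j\le2v_j/K$. If $g_j>2v_j/K$ and $j\ge2$, use the same bound at level $j-1$. It suffices because $B_j\subset B_{j-1}$, $g_{j-1}\le2v_{j-1}\le2v_j/K$ and $v_{j-1}\ge v_j/K^2$. Finally, if $g_1>2v_1/K$, then $g_2\le2K^2\ell$. In that case we delete the first level from the list and renumber the others. \qed

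\end{document}
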